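\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Kakeya bounds under the Wolff axioms]{Sharp finite field Kakeya bounds under the Wolff axioms in four, five and seven dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any finite field, of order $q$. Wolff showed that $q^{n-1}$ lines in $F^n$, with $O(q^{j-1})$ of them in each $j$-dimensional affine subspace, must cover $\gtrsim q^{(n+2)/2}$ points. This exponent is sharp for $n=3,4$. We show that it is not sharp in any higher dimension. The lines cover $\gtrsim q^4$ points when $n=5$ and $\gtrsim q^5$ points when $n=7$, and both bounds are optimal in every finite field. For general $n\ge 5$ they cover $\gtrsim q^{(2-\sqrt2)(n-4)+3}$ points. In four dimensions, when the hypothesis is imposed on all varieties of bounded degree, we raise Tao's exponent $3+\frac1{16}$ to $\frac72$, which is optimal whenever $q$ is a square.
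\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite field of order $q$ and characteristic $p$. Dvir \cite{dvir} proved that a subset of $F^n$ containing a line in every direction has $\gtrsim q^n$ points. His proof uses the directions in an essential way. The earlier geometric arguments used only the fact that the lines do not cluster, and this paper concerns what that fact alone implies.

\begin{definition}
A family $L$ of lines in $F^n$ obeys the \emph{Wolff axiom} if, for $2\le j\le n$, each $j$-dimensional affine subspace contains $O(q^{j-1})$ lines of $L$. In particular $|L|\lesssim q^{n-1}$. It obeys the \emph{generalized Wolff axiom} if each $j$-dimensional variety over $\overline F$ of degree at most $E$ contains $O_E(q^{j-1})$ lines of $L$.

An exponent $s$ is \emph{admissible} in dimension $n$ for one of these axioms if
\begin{equation}\label{adm}
|P|\gtrsim q^{s}\,\frac{|L|}{q^{n-1}}
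\end{equation}
whenever $L$ obeys the axiom and $P\subseteq F^n$ contains at least $\lambda q$ points of each line of $L$. Here $\lambda>0$ is fixed but arbitrary. The implied constant may depend on $n$, $\lambda$ and the constants in the axiom, but not on $F$.
\end{definition}

Thus, if $s$ is admissible, a union of $\sim q^{n-1}$ such lines has $\gtrsim q^s$ points.

\begin{theorem}[Wolff \cite{wolff}; see {\cite[Proposition 8.6]{mt}}]\label{wolff}
The exponent $(n+2)/2$ is admissible for the Wolff axiom.
\end{theorem}

For $n=3$ this is sharp when $q$ is a square, because of the Heisenberg group \cite{mt}. For $n=4$ it is sharp because of Tao's example of a quadric \cite{tao}. Tao asked about extending these examples to higher dimensions, and suggested that Theorem \ref{wolff} might cease to be sharp for large $n$. He also obtained the exponent $3+\frac1{16}$, up to an $\varepsilon$ loss and for odd $q$, for Besicovitch sets in $F^4$. That argument uses the directions essentially only through the generalized Wolff axiom. The Euclidean form of this axiom is the polynomial Wolff axiom of Guth and Zahl \cite{gz}.

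Over prime fields, the three-dimensional case of Theorem \ref{wolff} was improved in \cite{bkt}, and the optimal exponent $3$ was reached by Ellenberg and Hablicsek \cite{eh}. For plany families in $F^4$, \L aba, Rai Choudhuri and Zahl \cite{lrz} obtained the exponent $10/3$. In Euclidean space the Kakeya conjecture is now known in three dimensions \cite{wz} and has been announced in higher dimensions (see the account in \cite{kulkarni}). For arbitrary finite fields, however, we know of no improvement to Theorem \ref{wolff} under the Wolff axiom in any dimension.

We begin with the examples which limit what can be true.

\begin{proposition}\label{examples}
There is a family of $q^{n-1}$ lines in $F^n$, whose union has at most $q^s$ points, in each of the following cases.
\begin{itemize}
\item[(a)] $F$ is arbitrary, $n\geq 4$, $s=\lceil (2n+1)/3\rceil$, and the Wolff axiom holds.
\item[(b)] $q$ is a square, $n=4$, $s=7/2$, and the generalized Wolff axiom holds.
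\item[(c)] $q$ is not prime, $n=5$, $s=4$, and the generalized Wolff axiom holds.
\end{itemize}
\end{proposition}

The first two are products of the known examples. The third uses an automorphism of $F$ and does not need a large subfield. Our main result is the following.

\begin{theorem}\label{main}
For the Wolff axiom, the exponent $4$ is admissible in dimension $5$, the exponent $13/3$ in dimension $6$, and the exponent $5$ in dimension $7$. In every dimension $n\ge5$ the exponent
\[
(2-\sqrt2)(n-4)+3
\]
is admissible.
\end{theorem}

This confirms Tao's suggestion: Theorem \ref{wolff} is not sharp for any $n\geq 5$. By Proposition \ref{examples}(a), the bounds in dimensions $5$ and $7$ are optimal up to constants in every finite field. By part (c), the bound in dimension $5$ remains optimal under the generalized axiom when $q$ is not prime. We do not determine the optimal exponent for $n=6$ or $n\ge8$.

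We also find the best uniform exponent in the setting of \cite{tao}.

\begin{theorem}\label{four}
For the generalized Wolff axiom, the exponent $7/2$ is admissible in dimension $4$.
\end{theorem}

The proof of Theorem \ref{main} starts from the polynomial argument for the joints problem \cite{gk,kss,quilodran}. It shows that if $|P|\ll q^{k+1}$, then most lines through a typical point $x$ lie in a $k$-dimensional subspace $T_x$. We then induct on the dimension, using the planebrush of Katz and Zahl \cite{kz,lrz} in the higher-dimensional form that Kulkarni \cite{kulkarni} used for Euclidean tubes in separated directions. The resulting exponent for general $n$ is the one Katz and Tao \cite{kt} obtained for Besicovitch sets by arithmetic methods.

In five dimensions this induction gives only $11/3$. The main new ingredient is a second moment argument for the hyperplanes containing the spaces $T_x$, which gives $4$. The induction then gives the sharp bound in seven dimensions. Theorem \ref{four} is proved separately, by studying Gauss maps of surfaces, including the inseparable ones which are the obstruction in \cite{eh}.

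Section \ref{notation} fixes notation, and Section \ref{example-sec} gives the examples. Section \ref{comb-sec} collects combinatorial tools, and Section \ref{brush-sec} reduces Theorem \ref{main} to five dimensions. That case is outlined in Section \ref{heuristic-sec} and proved in Sections \ref{path-sec}--\ref{degenerate-sec}. Sections \ref{ag-sec} and \ref{four-sec} prove Theorem \ref{four}.

\section{Incidence notation}\label{notation}

We write $X\lesssim Y$ or $X=O(Y)$ for $X\le CY$, with $C$ as in \eqref{adm}, and $X\sim Y$ if also $Y\lesssim X$. We may always assume that $q$ is large.

A \emph{$j$-flat} is a $j$-dimensional affine subspace, and a \emph{plane} is a $2$-flat. Intersections $V\cap W$ and joins $V\vee W$ of flats are taken in the projective closure $\PP^n$, so the usual dimension formula holds. An \emph{incidence} is a pair $(x,l)$ with $x\in l$. Given $P$ and $L$ as in \eqref{adm}, we define the \emph{multiplicity}
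\[
\mu:=q|L|/|P|.
\]
Then \eqref{adm} says that $\mu\lesssim q^{n-s}$. Note that $\mu|P|\lesssim q^n$.

Varieties are taken over $K:=\overline F$. A line lies in a variety if its extension to $K$ does.

\section{The examples}\label{example-sec}

We prove Proposition \ref{examples}. All our lines will be graphs $t\mapsto(t,y(t))$ of affine maps.

\smallskip
\emph{Part} (a). For $a,b,c\in F$ the line
\[
y_1=a+bt,\qquad y_2=c+b^2t,\qquad y_3=a^2+(2ab-c)t
\]
lies on the quadric $y_1^2=y_3+ty_2$, which has $q^3$ points. It lies in the hyperplane $\gamma\cdot y=\alpha+\beta t$, where $\gamma\ne0$, exactly when
\[
\gamma_1a+\gamma_2c+\gamma_3a^2=\alpha,\qquad \gamma_1b+\gamma_2b^2+\gamma_3(2ab-c)=\beta .
\]
The first equation leaves $O(q^2)$ lines. A plane containing one of our lines lies in such a hyperplane with $\gamma_2=0$. Then there are at most two choices of $a$, and $q$ choices of $(b,c)$ for each. So these $q^3$ lines obey the Wolff axiom.

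Given families $L_1$ in $F\times V_1$ and $L_2$ in $F\times V_2$, their \emph{product} consists of the lines $t\mapsto(t,y(t),y'(t))$ with factors in $L_1$ and $L_2$. Products preserve the Wolff axiom. Indeed, suppose a flat of dimension $1+j$ projects onto a flat of dimension $1+j_1$ in $F\times V_1$. There are $O(q^{j_1})$ choices for the first factor of a line in it. Each choice confines the second factor to a flat of dimension $1+j-j_1$.

Write $n=1+3k+i$ with $0\le i\le2$. Take the product of $k$ copies of the quadric family and $i$ copies of the family of $q$ horizontal lines in $F^2$. Its union has at most $q^{1+2k+i}$ points, as required.

\smallskip
For the other two parts we use a standard fact. If an irreducible $j$-dimensional variety $Y$ of bounded degree is not a flat, then its lines form a variety of bounded degree and of dimension at most $2j-3$. Otherwise the pairs of points on these lines would be dense in $Y\times Y$, and $Y$ would contain the line through any two of its points.

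\smallskip
\emph{Part} (b). Let $G$ be the subfield of order $\sqrt q$, and let $t\mapsto\bar t$ be the conjugation. The $q^2$ lines
\[
y=a+bt,\qquad z=c+\bar at\qquad(a\in F;\ b,c\in G)
\]
lie in the Heisenberg set $\{z+\bar ty\in G\}$, which has $q^{5/2}$ points. Within a given plane, such a line is determined either by $b$ or by $c$. Any other irreducible surface of bounded degree contains $O(q)$ lines over $F$. So the generalized axiom holds in $F^3$.

Place a copy of this family in each of $q$ parallel hyperplanes of $F^4$. An irreducible variety either lies in one of these hyperplanes or meets each in lower dimension, so the generalized axiom persists.

\smallskip
\emph{Part} (c). Write $q=p^e$ with $e\ge2$, and set $Q=p^{\lfloor e/2\rfloor}$ and $Q'=q/Q$. Then $Q\le Q'\le q^{2/3}$. Let $\sigma$ denote the $Q$th power map, applied entrywise. Put $\tau=(1,t)^T$. To $2\times 2$ matrices $M,N$ we associate the line
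\[
y=M\tau,\qquad z=N^T\tau
\]
in $F\times F^2\times F^2$. Our family consists of the $q^4$ lines with $N=M^\sigma$. On each of them
\[
z_1+t^\sigma z_2=y_1^\sigma+ty_2^\sigma ,
\]
so their union has at most $q^4$ points.

Let $Y$ be irreducible, of bounded degree and of dimension $j\in\{2,3,4\}$. Suppose first that $Y$ is not a flat. Our family is the solution set of the four equations $N_{ik}=M_{ik}^Q$ and the four equations $M_{ik}=N_{ik}^{Q'}$. The lines of $Y$ form a variety of dimension at most $1$, $3$ or $5$ respectively. By B\'ezout's theorem, $Y$ contains $O(Q')$, $O(Q'^3)$ or $O(Q'^4Q)$ of our lines. In each case this is $O(q^{j-1})$.

Now let $Y$ be a flat. We may assume that it is spanned by lines of the family. Let $V\subseteq F^2\times F^2$ be the direction of its slices $t=\mathrm{const}$, so that $\dim V=j-1$. The matrices $M$ of our lines in $Y$ form a coset of the additive group
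\[
\mathcal A=\{M:\ (Mv,(M^\sigma)^Tv)\in V\text{ for all }v\in F^2\}.
\]
If the two projections of $V$ have dimensions $c$ and $c'$, then $|\mathcal A|\le q^{cc'}$. This is at most $q^{\dim V}$ unless $c=c'=2$, which we now assume.

If $\dim V=2$, then $(M^\sigma)^T=TM$ for a fixed matrix $T$. This system has at most $Q^4\le q^2$ solutions. If $\dim V=3$, then $\mathcal A$ is the kernel of a map $M\mapsto M^T\alpha+M^\sigma\beta$ with $\alpha,\beta\in F^2$ non-zero. This map already takes $q$ values on the matrices with $M^\sigma\beta=0$, so $|\mathcal A|\le q^3$. This completes the proof of Proposition \ref{examples}.

\section{Some combinatorics}\label{comb-sec}

Since two lines share at most one point, the Cauchy--Schwarz inequality shows that any set $I\subseteq P\times L$ of incidences obeys
\begin{equation}\label{easy}
|I|\lesssim |P|^{1/2}|L|+|P|.
\end{equation}

\begin{lemma}[Refinement]\label{refine}
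A non-empty set $I\subseteq P\times L$ has a non-empty subset in which each line that occurs does so at least $|I|/4|L|$ times, and each point that occurs does so at least $|I|/4|P|$ times.
\end{lemma}

\begin{proof}
Delete offending points and lines one at a time. At most half of $I$ is lost.
\end{proof}

\begin{lemma}[Variance]\label{variance}
Let $u\ge0$ be a function on the points of $\PP^j(F)$. For a hyperplane $H$ let $u(H)$ be the sum of $u$ over $H$. Then the mean $\bar u$ of $u(H)$ is at most $q^{-1}\sum u$, and
\[
\sum_H\big(u(H)-\bar u\big)^2\le q^{j-1}\sum u^2 .
\]
\end{lemma}

\begin{proof}
A point lies on at most a proportion $1/q$ of the hyperplanes, which gives the first claim. The Gram matrix of the point--hyperplane incidence matrix is $q^{j-1}$ times the identity plus a constant matrix. Apply it to $u$ minus its average.
\end{proof}

The next lemma is a form of the joints argument of \cite{gk,kss,quilodran}.

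\begin{lemma}[Planiness]\label{plany}
Let $1\le k<n$, and let $I\subseteq P\times L$ be a set of at least $\lambda q|L|$ incidences in $F^n$. Suppose that $|P|\le c_0q^{k+1}$, where $c_0=c_0(n,\lambda)>0$ is small. Then there are $k$-flats $T_x$ such that $l\subseteq T_x$ for at least half of the pairs $(x,l)\in I$.
\end{lemma}

\begin{proof}
We perform two operations for as long as possible. If a line has fewer than $\lambda q/2$ remaining incidences, we delete it. If the remaining lines at a point $x$ lie in a $k$-flat, we call that flat $T_x$ and delete $x$. The first operation removes at most $|I|/2$ incidences in total. So it suffices to show that every point is eventually deleted.

Suppose that a non-empty set $P'$ survives. Each of its points lies on $k+1$ lines with independent directions, and each of these lines has at least $\lambda q/2$ points of $P'$. A generic linear map $K^n\to K^{k+1}$ preserves these properties. Let $f$ be a non-zero polynomial of least degree which vanishes on the image of $P'$. Then $\deg f\lesssim|P|^{1/(k+1)}$, so $\deg f<\lambda q/2$ and $f$ vanishes on the lines just mentioned. Hence $\nabla f$ vanishes on the image of $P'$, and so is zero by minimality. Thus $f$ is a $p$th power, which again contradicts minimality.
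\end{proof}

\section{Reduction to five dimensions}\label{brush-sec}

\begin{proposition}\label{brush}
Let $n\ge5$. Suppose that the Wolff axiom implies $\mu\lesssim q^{\kappa_j}$ in each dimension $3\le j<n$. Then, for $L$ obeying the Wolff axiom in $F^n$ and $P$ as in \eqref{adm}, either $\mu\lesssim q$ or there is an integer $2\le k\le n-2$ with
\begin{equation}\label{recursion}
\mu\lesssim q^{n-k}\qquad\text{and}\qquad \mu\lesssim q^{(k-1)/2}+q^{(n-2+\kappa_{k+1})/3}.
\end{equation}
\end{proposition}

\begin{proof}
Let $k\ge1$ be least with $|P|\le c_0q^{k+1}$. If $k=1$, then Lemma \ref{plany} gives $\mu\lesssim1$. Otherwise $|P|\gtrsim q^k$, and so $\mu\lesssim q^{n-k}$. We may therefore assume that $2\le k\le n-2$.

By Lemmas \ref{plany} and \ref{refine}, there is a non-empty set of incidences in which every line has $\gtrsim q$ points, and every point $x$ has $\gtrsim\mu$ lines, all in a $k$-flat $T_x$. Fix such a point $x$. Its lines carry $\gtrsim\mu q$ points of $T_x$, and these points have $\gtrsim\mu^2q$ incidences.

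If half of these incidences involve lines contained in $T_x$, then $T_x$ contains $\gtrsim\mu^2$ lines. The Wolff axiom then gives $\mu^2\lesssim q^{k-1}$.

Otherwise $\gtrsim\mu^2q$ lines meet $T_x$ in exactly one point. Each lies in a unique $(k+1)$-flat $\Pi\supset T_x$, and the sets $\Pi\setminus T_x$ are disjoint. Apply the hypothesis inside each $\Pi$, to these lines and the points of $P\cap\Pi\setminus T_x$. Summing over $\Pi$ gives
\[
|P|\gtrsim q^{1-\kappa_{k+1}}\mu^2q .
\]
Since $\mu|P|\lesssim q^n$, the claim follows.
\end{proof}

By Theorem \ref{wolff} we may take $\kappa_3=1/2$ and $\kappa_4=1$. Put $a=\sqrt2-1$ and $\phi(n)=a(n-4)+1$, so that $\kappa_j\le\phi(j)$ for $j=3,4$. We claim that $\mu\lesssim q^{\phi(n)}$ for all $n\geq 5$, and argue by induction.

If $k\ge n-\phi(n)$, the first bound in \eqref{recursion} suffices. Otherwise we use the second. We have $(k-1)/2\le\phi(n)$, because $3\phi(n)\ge n-1$. Also the identity $a(2+a)=1$ gives
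\[
n-2+\phi(k+1)\le n-2+\phi\big(n-\phi(n)+1\big)=3\phi(n).
\]
This proves the claim. As $n-\phi(n)=(2-\sqrt2)(n-4)+3$, the last assertion of Theorem \ref{main} follows.

In Sections \ref{path-sec}--\ref{degenerate-sec} we show that one may take $\kappa_5=1$. Granting this, \eqref{recursion} gives $\mu\lesssim q^{5/3}$ for $n=6$. For $n=7$ it gives $\mu\lesssim q^2$, by the first bound when $k=5$ and by the second when $k\le4$. Thus only the five-dimensional case of Theorem \ref{main} remains.

\section{A heuristic argument in five dimensions}\label{heuristic-sec}

This section is informal and is not used later. Suppose that $q^4$ lines in $F^5$ cover only $q^4/A$ points, where $A$ is large. A typical point $x$ then lies on $Aq$ lines, all in a $3$-flat $T_x$. An average plane through $x$ in $T_x$ contains $A$ of them.

There are $A^2q^4$ ways to take two steps along lines from $x$. Hence two typical points $x,z$ have $A^3$ common neighbours. These all lie on $T_x\cap T_z$, which we expect to be a line. So the plane spanned by this line and $z$ contains $A^3$ lines through $z$, which is $A^2$ times the average.

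Now let $z$ move along a line $l'$ which meets one of the lines through $x$. All the overfull planes that arise lie in the single hyperplane $T_x\vee l'$. This hyperplane is thus overfull at about $q$ points of $l'$ at once. By Lemma \ref{variance}, only $o(q^2)$ hyperplanes through $l'$ can behave in this way. But as $x$ varies, $T_x\vee l'$ takes $\gtrsim q^2$ values, which is a contradiction.

There are two difficulties in making this rigorous. Many points of $l'$ might share one overfull plane, which would weaken the variance bound. We shall use the symmetry between $x$ and $z$ to show that the plane is then correspondingly fuller. Also, the flats $T_x$ need not be in general position, and we exclude that possibility using the Wolff axiom.

\section{Preliminary estimates for paths}\label{path-sec}

Suppose that $n=5$ and that $\mu/q$ is large. Then $|P|\le c_0q^4$. By Lemmas \ref{plany} and \ref{refine}, and after adjusting $\lambda$, it suffices to prove the following.

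\begin{proposition}\label{five}
Let $L$ obey the Wolff axiom in $F^5$, and let $I\subseteq P\times L$ be a non-empty set of incidences. Suppose that each line of $L$ has at least $\lambda q$ incidences in $I$. Suppose also that each $x\in P$ has at least $Aq$ incidences in $I$, all with lines in a $3$-flat $T_x$. Then $A\lesssim1$.
\end{proposition}

We assume that $A$ is large and seek a contradiction. We write $o(1)$ for quantities tending to $0$ as $A\to\infty$, uniformly in $F$. Note that $A\lesssim q$, so $1/q=o(1)$.

Until the end of Section \ref{degenerate-sec}, the phrases ``points of $l$'' and ``lines at $x$'' refer to incidences in $I$. Let $\mu(x)\geq Aq$ be the number of lines at $x$. For a plane $\alpha$ with $x\in\alpha\subset T_x$, let $\theta_x(\alpha)$ be the proportion of these lines which lie in $\alpha$.

We choose a random \emph{path}
\[
\omega=(x,l,y,l',z)
\]
as follows. First choose $y$ with probability $\pi(y):=\mu(y)/|I|$. Then choose lines $l,l'$ at $y$, a point $x$ of $l$, and a point $z$ of $l'$, uniformly and independently. The law of $\omega$ is invariant under reversal, and each of its four incidences is uniform in $I$. Given a line, each of its points has probability $O(1/q)$. Since $|I|\lesssim q^5$, we have $\pi(x)\gtrsim A/q^4$ for all $x$.

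Call $(l,y,l')$ \emph{thin} if $l\ne l'$ and $\theta_y(l\vee l')\le2/q$. For fixed $y$ and $l$, and any plane $\alpha\supset l$, the definition gives
\begin{equation}\label{thin}
\Prob\big(l'\subset\alpha\text{ and }(l,y,l')\text{ is thin}\ \big|\ y,l\big)\le2/q .
\end{equation}
Call an incidence $(x,l)$ \emph{simple} if no other point $x'$ of $l$ has $T_{x'}=T_x$.

\begin{lemma}\label{typical}
With probability $1-o(1)$, the triple $(l,y,l')$ is thin, the four incidences of $\omega$ are simple, and $T_x\ne T_y\ne T_z$.
\end{lemma}

\begin{proof}
The lines through $y$ in $T_y$ are the points of a projective plane. Apply Lemma \ref{variance} to the uniform probability measure on the lines at $y$. This gives
\[
\sum_{\alpha:\ \theta_y(\alpha)>2/q}\theta_y(\alpha)^2\le 4q/\mu(y)\le4/A .
\]
Also $l=l'$ with probability at most $1/Aq$. This proves the first claim.

If $t\le Aq/2$ points have the same flat $T$, then $T$ contains at least $tAq/2$ lines. Hence $t\lesssim q/A$ by the Wolff axiom. So each $3$-flat equals $T_x$ for only $O(q/A)$ points $x$. It follows that at any point only $O(q/A)$ of the lines give incidences that are not simple. Finally, $x\ne y\ne z$ with probability $1-O(1/q)$.
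\end{proof}

Let $G$ be a set of paths with $\Prob(G)\gtrsim1$. Call a path in $G$ with endpoints $x_0,z_0$ \emph{popular} if
\[
\Prob(\omega\in G,\ x=x_0,\ z=z_0)\ge\tfrac12\Prob(G)\,\pi(x_0)\pi(z_0).
\]

\begin{lemma}\label{popular}
The popular paths have probability at least $\frac12\Prob(G)$. If $x,z$ are the endpoints of a popular path, then $G$ contains $\gtrsim A^2\mu(z)/q\ge A^3$ paths from $x$ to $z$.
\end{lemma}

\begin{proof}
The first claim holds because $\pi$ is a probability measure. A single path ending at $z$ has probability $\lesssim\pi(z)/(\mu(z)Aq^3)$. Since $\pi(x)\gtrsim A/q^4$, the second claim follows.
\end{proof}

\section{Construction of overfull hyperplanes}\label{skew-sec}

In this section we reach a contradiction under the assumption
\begin{equation}\label{skew}
\Prob(T_x\cap T_y=l)\ge1/100 .
\end{equation}
Note that $T_x\cap T_y=l$ implies $T_x\vee T_y=\PP^5$.

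\smallskip
\noindent\textbf{Step 1: paths in general position.} Put $H=T_x\vee l'$, $H'=T_z\vee l$ and $B=10^6$. Let $G$ be the set of paths with the following properties.
\begin{itemize}
\item[(G1)] The triple $(l,y,l')$ is thin, $T_x\cap T_y=l$, and $T_y\cap T_z=l'$. In particular $H$ and $H'$ are hyperplanes.
\item[(G2)] At most $B$ points $x'$ of $l$ have $T_{x'}\subset H$, and at most $B$ points $z'$ of $l'$ have $T_{z'}\subset H'$.
\item[(G3)] $H\ne H'$.
\end{itemize}
The set $G$ is invariant under reversal. We check that $\Prob(G)\gtrsim1$.

Given $y$, the two halves of the path are independent and have the same law. So (G1) has probability at least $10^{-4}-o(1)$, by \eqref{skew}, Cauchy--Schwarz and Lemma \ref{typical}.

Next fix $x,l,y$ with $(x,l)$ simple and $T_x\cap T_y=l$. For each point $x'\ne x$ of $l$, at most one hyperplane contains both $T_x$ and $T_{x'}$. Such a hyperplane meets $T_y$ in a plane through $l$. By \eqref{thin}, the probability that the triple is thin and $T_{x'}\subset H$ is at most $2/q$. Sum over $x'$, and use Markov's inequality and symmetry. We find that (G1) holds and (G2) fails with probability at most $4/B+o(1)$.

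Finally, given $x,l,y,l'$, at most $B$ choices of $z$ satisfy (G1), (G2) and $H'=H$. So (G3) costs only $O(1/q)$, and $\Prob(G)\gtrsim1$.

For a path in $G$ we have $T_z\not\subset H$, and so $T_x\vee T_z=\PP^5$. Therefore
\[
m:=T_x\cap T_z
\]
is a line through $y$. By (G1) it differs from $l$ and $l'$, and $z\notin T_x$. The plane $m\vee l'$ lies in $T_z\cap H$ and meets $T_x$ exactly in $m$.

\smallskip
\noindent\textbf{Step 2: the plane $m\vee l'$ is overfull.} For a popular path $\omega\in G$, let $a(\omega)$ be the number of points $x'$ of $l$ such that $(x',l,y,l',z)$ is a popular path with the same line $m$. Define $b(\omega)$ in the same way by varying $z$. We claim that
\begin{equation}\label{overfull}
\theta_z(m\vee l')\ge c\,a(\omega)A^2/q
\end{equation}
for some constant $c\gtrsim1$.

For each of the $a(\omega)$ points $x'$, Lemma \ref{popular} gives $\gtrsim A^2\mu(z)/q$ paths in $G$ from $x'$ to $z$. Their middle points $y'$ are distinct and lie on $T_{x'}\cap T_z=m$. Discarding $y'=y$ does not affect the order of this count.

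No remaining point $y'$ can arise from two different points $x',x''$ of $l$. If it did, then $T_{y'}$ would contain $y'$, $x'$ and $x''$, and hence the plane $m\vee l$. This plane also lies in $T_{x'}$. But $T_{x'}\cap T_{y'}$ is a line, by (G1).

Thus there are $\gtrsim a(\omega)A^2\mu(z)/q$ distinct middle points on $m$. Since $z\notin m$, they are joined to $z$ by distinct lines, all in $m\vee l'$. This proves \eqref{overfull}.

\smallskip
\noindent\textbf{Step 3: a weight which does not depend on $x$.} Fix $l'$. For a plane $\alpha\supset l'$, let $u(\alpha)$ be the largest integer $j\ge0$ such that at least $j$ points $z$ of $l'$ satisfy
\[
\alpha\subset T_z\qquad\text{and}\qquad\theta_z(\alpha)\ge c\,jA^2/q .
\]
For each $z$, the sum of $\theta_z(\alpha)$ over the planes $l'\subset\alpha\subset T_z$ is $1+q/\mu(z)\le2$. Hence
\begin{equation}\label{l2}
\sum_\alpha u(\alpha)\le\sum_\alpha u(\alpha)^2\le\frac{q}{cA^2}\sum_z\sum_{l'\subset\alpha\subset T_z}\theta_z(\alpha)\lesssim\frac{q^2}{A^2}.
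\end{equation}

Given $x,l,y,l'$, let $Z$ be the set of points $z$ for which $\omega$ is popular and $a(\omega)\ge b(\omega)$. Divide $Z$ into classes according to the line $m$. If a class has $j$ elements, then each of them has $a(\omega)\ge b(\omega)\ge j$. So $u(m\vee l')\ge j$ by \eqref{overfull}. Different classes give different planes in $H$. Therefore, when $Z$ is non-empty,
\[
\sum_{l'\subset\alpha\subset H}u(\alpha)\ge|Z| .
\]

Reversal preserves popularity and exchanges $a$ with $b$. So $z\in Z$ with probability $\gtrsim1$. Consequently there is a constant $c'\gtrsim1$ with $\Prob(|Z|\ge c'q)\gtrsim1$. Let $\mathcal H(l')$ be the set of hyperplanes $H_0\supset l'$ with $\sum_{\alpha\subset H_0}u(\alpha)\ge c'q$. We have shown that
\begin{equation}\label{lower}
\Prob\big(Z\ne\emptyset\text{ and }H\in\mathcal H(l')\big)\gtrsim1 .
\end{equation}

\smallskip
\noindent\textbf{Step 4: counting hyperplanes.} The planes and hyperplanes through $l'$ are the points and planes of a copy of $\PP^3$. Apply Lemma \ref{variance} to $u$. By \eqref{l2} the mean is $O(q/A^2)$, which is less than $c'q/2$. We obtain $|\mathcal H(l')|q^2\lesssim q^2\sum u^2$, and so
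\begin{equation}\label{few}
|\mathcal H(l')|\lesssim q^2/A^2 .
\end{equation}

On the other hand, fix $l'$, $y$ and a hyperplane $H_0\supset l'$. Consider the event that $Z\ne\emptyset$ and $H=H_0$. It can occur only if $T_y\not\subset H_0$, because $T_x\vee T_y=\PP^5$. It then requires that $(l,y,l')$ be thin and that $l$ lie in the plane $T_y\cap H_0$. By \eqref{thin} and symmetry this has probability at most $2/q$. Given $l$, condition (G2) leaves at most $B$ choices for $x$. So the event has probability $O(q^{-2})$.

By \eqref{few}, the probability in \eqref{lower} is therefore $O(A^{-2})$. This contradiction rules out \eqref{skew}.

\section{The degenerate cases}\label{degenerate-sec}

Since \eqref{skew} fails, Lemma \ref{typical} shows that $T_x\cap T_y$ is a plane with probability at least $0.98$. Choose a third independent point $x'$ of $l$. With probability at least $0.94$, the flats $T_x,T_y,T_{x'}$ meet pairwise in planes. Projecting from $l$ turns them into three pairwise intersecting lines in $\PP^3$, which must be concurrent or coplanar. So one of the events $T_{x'}\supset T_x\cap T_y$ and $T_{x'}\subset T_x\vee T_y$ holds, with $T_x\cap T_y$ a plane, with probability at least $0.47$.

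For each $l$, fix the pair $x,y$ which maximizes the conditional probability of this event. Keep only the incidences $(x',l)$ for which the event holds, and apply Lemma \ref{refine}. The hypotheses of Proposition \ref{five} survive, with $\lambda/10$ and $A/10$ in place of $\lambda$ and $A$. We rename the new configuration and redefine the random path accordingly, so that Section \ref{path-sec} applies again. One of the following now holds.
\begin{itemize}
\item (Concurrent case) For each $l$ there is a plane $\alpha_l\supset l$ with $\alpha_l\subset T_x$ for all points $x$ of $l$.
\item (Coplanar case) For each $l$ there is a hyperplane $H_l$ with $T_x\subset H_l$ for all points $x$ of $l$.
\end{itemize}
In both cases, if $T_x\ne T_y$ then $T_x\cap T_y$ is a plane and $T_x\vee T_y$ is a hyperplane.

\begin{lemma}\label{spread}
We have $\Prob(T_x\vee T_y=T_y\vee T_z)=o(1)$.
\end{lemma}

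\begin{proof}
Call $(x,l,y)$ \emph{regular} if $T_x\ne T_y$ and $\theta_x(T_x\cap T_y)\le1/2$. If $l$ lies in a plane with $\theta_x>1/2$, then a second random line at $x$ fails to form a thin triple with $l$ with probability greater than $1/2$. So Lemma \ref{typical} shows that $(x,l,y)$ is regular with probability $1-o(1)$.

Fix $y$ and a hyperplane $H\supset T_y$. Each regular $(x,l,y)$ with $T_x\subset H$ supplies at least $Aq/2$ lines in $H$ which meet $T_y$ only at $x$. As $H$ contains $O(q^3)$ lines, there are $O(q^2/A)$ such points $x$. Given $y$, each has probability $O(1/(Aq^2))$. The total is $O(A^{-2})$. Now condition on $y,l',z$ with $T_y\neq T_z$, and take $H=T_y\vee T_z$.
\end{proof}

\noindent\textbf{The concurrent case.} Let $G$ now be the set of paths with
\[
T_x\ne T_y,\qquad z\notin T_x,\qquad T_z\not\subset T_x\vee T_y .
\]
If $T_x\ne T_y$ and $y\neq z\in T_x$, then $l'\subset T_x\cap T_y=\alpha_l$. Hence \eqref{thin} and Lemmas \ref{typical} and \ref{spread} give $\Prob(G)=1-o(1)$.

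For a path in $G$ we have $T_x\vee T_y=T_x\vee z$. This hyperplane meets $T_z$ in a plane, and it contains $\alpha_{l'}$. Thus
\[
\alpha_{l'}=(T_x\vee z)\cap T_z
\]
depends only on the endpoints. Distinct paths in $G$ from $x$ to $z$ use distinct lines $l'$, since $y$ is the only point of $l'\cap T_x$. By Lemma \ref{popular}, for $\gtrsim|I|$ incidences $(z,l')$ there are $\gtrsim A^3$ lines $l''$ at $z$ with $\alpha_{l''}=\alpha_{l'}$.

For a plane $\alpha$, let $t_\alpha$ be the number of lines $l$ with $\alpha_l=\alpha$. The Wolff axiom gives $t_\alpha\lesssim q$. Two lines meet at most once, so the number of incidences just described is
\[
\lesssim\sum_\alpha t_\alpha^2/A^3\lesssim q|L|/A^3\lesssim|I|/A^3 .
\]
This is a contradiction.

\smallskip
\noindent\textbf{The coplanar case.} Let $H\supset T_y$ be a hyperplane. Call a line $l'$ at $y$ \emph{$H$-isolated} if $y$ is its only point whose flat lies in $H$. Let $Y_H$ be the set of points $y$ with $T_y\subset H$ at which at least half of the lines are $H$-isolated. All these lines lie in $H$, and they are distinct for distinct $y$. So the Wolff axiom gives
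\[
|Y_H|\lesssim q^2/A .
\]

Suppose that $(y,l')$ is simple and $H_{l'}\ne H_l$. Then $H_l\cap H_{l'}=T_y$, and so $l'$ is $H_l$-isolated. By Lemmas \ref{typical} and \ref{spread}, this happens with probability $1-o(1)$. Hence $y\in Y_{H_l}$ for $(1-o(1))|I|$ incidences $(y,l)$.

Let $L_H=\{l:H_l=H\}$. Each point belongs to at most $q+1$ of the sets $Y_H$. By \eqref{easy}, the number of incidences with $y\in Y_{H_l}$ is
\[
\lesssim\sum_H\big(|Y_H|^{1/2}|L_H|+|Y_H|\big)\lesssim A^{-1/2}q|L|+q|P|\lesssim A^{-1/2}|I| .
\]
This is again a contradiction. The proofs of Proposition \ref{five} and Theorem \ref{main} are complete.

\section{Some algebraic geometry}\label{ag-sec}

We turn to Theorem \ref{four}. We need to understand surfaces in $K^4$ defined by equations whose degree may be as large as a small multiple of $q$. The first lemma separates the components of such a surface and finds reduced equations for them. Results of this type go back to Chardin and Philippon \cite{cp}. We give a short proof using the Frobenius roots of \cite{bms}.

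\begin{lemma}\label{roots}
Let $f,h\in R:=K[x_1,\dots,x_4]$ be coprime and of degree at most $d$. The components $S_1,S_2,\dots$ of $\{f=h=0\}$ can be ordered so that, for each $j$, there are polynomials $w,g_1,g_2$ of degree at most $3d$ with the following properties.
\begin{itemize}
\item[(i)] $w$ vanishes on $S_1,\dots,S_{j-1}$ but not on $S_j$.
\item[(ii)] $g_1$ and $g_2$ vanish on $S_j$, and their gradients are independent at a general point of $S_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\fa=(f,h)$. Let $\fp_j$ be the ideal of $S_j$, and let $R_j$ be the localization at $\fp_j$. Choose $B$ with $\fp_j^B\subseteq\fa R_j$ for all $j$. Choose finitely many generators for each $\fp_j$, and elements $v_j\in\bigcap_{i\ne j}\fp_i\setminus\fp_j$. Let $Q$ be a power of $p$ so large that any product of at most $B$ of these polynomials has degree at most $Qd$.

Every $g\in R$ can be written uniquely as $\sum_\gamma x^\gamma g_\gamma^Q$, with $\gamma\in\{0,\dots,Q-1\}^4$. We call the $g_\gamma$ the \emph{roots} of $g$. They have degree at most $(\deg g)/Q$. For an ideal $\fb$ of $R_j$, let $\fb^{[Q]}$ be the ideal generated by the $Q$th powers of its elements. The monomials $x^\gamma$ form a basis of $R_j$ over its subring of $Q$th powers. Hence $g\in\fb^{[Q]}$ if and only if all roots of $g$ lie in $\fb$.

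Let $\nu_j$ be the largest integer with $\fa^{\nu_j}\not\subseteq(\fp_jR_j)^{[Q]}$. Then $0\le\nu_j<2Q$. Order the components so that $\nu_1\le\nu_2\le\cdots$, and fix $j$. Choose a product $g$ of $\nu_j$ factors, each equal to $f$ or $h$, with $g\notin(\fp_jR_j)^{[Q]}$.

Since $v_j$ is a unit of $R_j$, some root $w$ of $v_j^Bg$ lies outside $\fp_j$. For $i<j$ we have $v_j^Bg\in\fa^{\nu_j+1}R_i\subseteq(\fp_iR_i)^{[Q]}$, and so $w\in\fp_i$. This gives (i).

Next, $g\fp_j^B\subseteq(\fp_jR_j)^{[Q]}$. Multiplying $g$ by fewer than $B$ generators of $\fp_j$, we therefore obtain $g'\notin(\fp_jR_j)^{[Q]}$ with $g'\fp_j\subseteq(\fp_jR_j)^{[Q]}$. Let $\fb\subseteq\fp_jR_j$ be generated by the roots of the polynomials $g't$, where $t$ runs over the generators of $\fp_j$. These roots have degree at most $3d$.

For each such $t$ we have $g't^Q\in\fb^{[Q]}$. Thus $g'_\gamma t\in\fb$ for every $\gamma$. Some $g'_\gamma$ is a unit of $R_j$, so $\fb=\fp_jR_j$. Now (ii) follows from the Jacobian criterion.
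\end{proof}

Fix a component $S=S_j$ and put $g=(g_1,g_2)$. Name the coordinates $(u,z)=(u_1,u_2,z_1,z_2)$ so that $J:=\det(\partial g/\partial z)$ does not vanish identically on $S$. The set $U:=S\cap\{J\ne0\}$ is smooth, with local coordinates $u$. Define the Hasse derivatives of a regular function $\varphi$ on $U$ by the Taylor expansion
\[
\varphi(u+t)=\sum_\beta D^\beta\varphi(u)\,t^\beta .
\]
We write $\partial_1,\partial_2$ for those of first order.

\begin{lemma}\label{hasse}
If $\varphi$ is a polynomial of degree $O(d)$, then $J^{2|\beta|+1}D^\beta(\varphi/J)$ agrees on $U$ with a polynomial of degree $O((1+|\beta|)d)$.
\end{lemma}

\begin{proof}
We solve $g(u+J^2t,z+J\zeta)=0$ for a power series $\zeta(t)$ with $\zeta(0)=0$. Expand the equation, multiply by the adjugate of $g_z$, and divide by $J^2$. This gives
\[
\zeta=-\operatorname{adj}(g_z)\Big(g_ut+\sum_{|\gamma|+|\delta|\ge2}g_{\gamma\delta}\,J^{2|\gamma|+|\delta|-2}\,t^\gamma\zeta^\delta\Big),
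\]
where the $g_{\gamma\delta}$ are the Taylor coefficients of $g$. By induction, the coefficient of $t^\beta$ in $\zeta$ is a polynomial of degree at most $6d(2|\beta|-1)$. Hence the coefficients of $t^\beta$ in $\varphi(u+J^2t,z+J\zeta)$ and in $J(u+J^2t,z+J\zeta)/J$ are polynomials of degree $O((1+|\beta|)d)$. The second series has constant term $1$. Dividing the first series by the second proves the claim.
\end{proof}

The next lemma treats separable and inseparable Gauss maps together. Its first step, extracting the largest possible root of the Gauss map, is familiar from the theory of non-classical curves; see \cite{hv}.

\begin{lemma}\label{gauss}
Suppose that $S$ is not a plane and that $d\le cq$, with $c>0$ a small absolute constant. There is a set $U'\subseteq U$ such that:
\begin{itemize}
\item[(i)] all but $O(d\deg S)$ of the lines in $S$ have only $O(d)$ points outside $U'$;
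\item[(ii)] each point of $U'$ lies on at most $\sqrt q+1$ lines of $S$ defined over $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $B_i=\partial_iz$ for $i=1,2$, and $B_0=z-u_1B_1-u_2B_2$. These vector-valued functions are the coefficients of the tangent plane. Their entries have the form $\varphi/J$ with $\deg\varphi=O(d)$. They are not all constant, since $S$ is not a plane.

Let $Q\ge1$ be the largest power of $p$ such that all the entries are $Q$th powers in the function field of $S$. Write $B_i=b_i^Q$ entrywise. The $b_i$ are regular on $U$, because $U$ is normal. By maximality of $Q$, some first derivative $\psi$ of an entry of some $b_i$ is not identically zero. Let $U'=U\cap\{\psi\ne0\}$.

The function $\psi^Q$ is a Hasse derivative of order $Q$ of an entry of $B_i$. By Lemma \ref{hasse}, $J^{2Q+1}\psi^Q$ agrees on $U$ with a polynomial $\Psi$ of degree $O(Qd)$. A line meeting $U$ on which $\psi$ vanishes has multiplicity at least $Q$ in the intersection of $S$ with $\{\Psi=0\}$. By B\'ezout's theorem there are $O(d\deg S)$ such lines. The same bound holds for the lines on which $J$ vanishes. On any other line, each zero of $\psi$ in $U$ is a zero of $\Psi$ of order at least $Q$. This proves (i).

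Now let $x\in U'$, and let $t\mapsto x+tv$ be a line of $S$ defined over $F$. Its direction is determined by its $u$-components $[v_1:v_2]\in\PP^1(F)$. The line lies in the tangent plane at each of its points in $U$. So the functions
\[
v_1B_1+v_2B_2\qquad\text{and}\qquad B_0+u_1(x)B_1+u_2(x)B_2
\]
are constant along it. Taking the coefficient of $t^Q$, and evaluating everything at $x$, we get
\begin{equation}\label{form}
\sum_{i,k=1}^2v_iv_k^Q(\partial_kb_i)^Q=0,\qquad\quad
\sum_{k=1}^2v_k^Q\Big((\partial_kb_0)^Q+\sum_{i=1}^2u_i(\partial_kb_i)^Q\Big)=0 .
\end{equation}
If $\partial_kb_i(x)=0$ for all $i,k\in\{1,2\}$, then $\psi$ is a derivative of an entry of $b_0$, and the second equation determines $[v_1:v_2]$. So we may assume that some component of the first equation has a non-zero coefficient matrix. There are three cases.

If $Q=1$, the quadratic part of the Taylor series of $z$ at $x$ is non-zero. It vanishes at $(v_1,v_2)$, so there are at most two lines.

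If $Q\ge q$, then on the line each entry of each $B_i$ is a $Q$th power and is a rational function of degree $O(d)<Q$. It is therefore constant. Hence $v_1\partial_1b_i+v_2\partial_2b_i=0$ for all $i$. Since $\psi(x)\ne0$, there is at most one line.

If $1<Q<q$, suppose that there are at least three lines. After a change of basis over $F$, three of their directions are $[1:0]$, $[0:1]$ and $[1:1]$. The non-zero component of the first equation in \eqref{form} is then a non-zero multiple of $v_1v_2^Q-v_1^Qv_2$. Its zeros in $\PP^1(F)$ form the projective line over $\{t\in F:t^Q=t\}$. This is a proper subfield of $F$, so it has at most $\sqrt q$ elements.
\end{proof}

\begin{proposition}\label{surface}
Let $f,h$ be coprime and of degree at most $d\le cq$, where $c=c(\lambda)>0$ is small. Let $L$ obey the Wolff axiom and consist of lines in $\{f=h=0\}$, each with at least $\lambda q$ points in $P$. Then
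\[
|L|\lesssim d\deg f\deg h+q^{-1/2}|P| .
\]
\end{proposition}

\begin{proof}
Order the components as in Lemma \ref{roots}. Assign each line, and each point of $P$ on the surface, to the first component containing it. This gives disjoint sets $L_j$ and $P_j$. By Lemma \ref{roots}(i) and B\'ezout's theorem, all but $O(d\deg S_j)$ lines of $L_j$ have at least $\lambda q-O(d)$ points in $P_j$.

If $S_j$ is not a plane, Lemma \ref{gauss} gives $|L_j|\lesssim d\deg S_j+q^{-1/2}|P_j|$. If $S_j$ is a plane, then $|L_j|\lesssim q$. In that case \eqref{easy} gives $|L_j|\lesssim d+q^{-1}|P_j|$. Now sum over $j$.
\end{proof}

Finally we need to know that a hypersurface of intermediate degree has relatively few points.

\begin{lemma}\label{weil}
For each $\eta>0$ there are $M,c>0$ with the following property. An irreducible hypersurface in $K^4$ of degree $D$, where $M<D\le c\sqrt q$, has fewer than $\eta Dq^3$ points in $F^4$.
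\end{lemma}

\begin{proof}
Let $N$ be the number of points. If the hypersurface is not defined over $F$, these points also lie on a conjugate hypersurface, and $N\le D^2q^2$. Otherwise let $f\in F[x_1,\dots,x_4]$ be its equation. Choose $\nu\in F^4$ and $\xi,\xi'\in F^3$ uniformly, and consider
\[
f_*(s,t)=f\big(\nu+s(1,\xi)+t(0,\xi')\big).
\]
For each fixed $\xi,\xi'$, the expected number of zeros of $f_*$ in $F^2$ is $N/q^2$. The top-degree part of $f$ vanishes at $(1,\xi)$ with probability at most $D/q\le1/2$. We discard those $\xi$, so that $f_*$ has degree $D$ and at most $Dq$ zeros.

We use the effective Bertini theorem of Kaltofen \cite{kaltofen}, in the form given by Cafure and Matera \cite[Section 3]{cm}. It states that for absolutely irreducible $f$ of degree $D>M$, the polynomial $f_*$ has an irreducible factor of degree at most $M$ with probability $O(M^3D^2/q)$.

A plane curve of degree $e$ which is irreducible over $F$ has at most $q+1+e^2\sqrt q$ points. This is Weil's bound \cite{ap} if the curve is absolutely irreducible, and follows from B\'ezout's theorem otherwise. Summing over the factors of $f_*$, we obtain
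\[
N/q^2\lesssim Dq/M+D^2\sqrt q+M^3D^3\le Dq\,(M^{-1}+c+M^3c^2).
\]
Take $M$ large and then $c$ small.
\end{proof}

\section{Four dimensions}\label{four-sec}

We now prove Theorem \ref{four}, that is, the bound $|L|\lesssim q^{-1/2}|P|$. We may assume that $|P|\le q^{1/2}|L|\lesssim q^{7/2}$.

Select lines of $L$ one at a time, for as long as some line has at least $\lambda q/2$ points of $P$ not yet covered. This selects $O(|P|/q)$ lines. Every line of $L$ has at least $\lambda q/2$ points on the selected lines. So a polynomial of degree less than $\lambda q/2$ which vanishes on the selected lines vanishes on all of $L$. Counting parameters, we find a non-zero polynomial which vanishes on $L$ and has degree
\[
D\lesssim(|P|/q)^{1/3}\lesssim q^{5/6}.
\]

Let $f_1,f_2,\dots$ be its distinct irreducible factors over $K$, with degrees $D_i$. Assign each line, and each point of $P$ in the zero set, to the first factor which vanishes on it. This gives disjoint sets $L_i$ and $P_i$. Each line of $L_i$ has at least $\lambda q-D\ge\lambda q/2$ points in $P_i$. Since $\sum D_i^3\le D^3\lesssim|P|/q$, it suffices to prove
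\begin{equation}\label{component}
|L_i|\lesssim D_i^3+q^{-1/2}|P_i| .
\end{equation}
Fix a small constant $\eta=\eta(\lambda)>0$.

\smallskip
\noindent\textbf{Case 1 (dense case): $|P_i|\ge\eta D_iq^3$.} By Lemma \ref{weil}, either $D_i\lesssim1$ or $D_i\gtrsim\sqrt q$. In the first event the generalized Wolff axiom gives $|L_i|\lesssim q^2\lesssim|P_i|/q$. In the second, $|L_i|\lesssim q^3\lesssim q^{-1/2}|P_i|$.

\smallskip
\noindent\textbf{Case 2 (sparse case): $|P_i|<\eta D_iq^3$.} Repeat the selection procedure for $L_i$ and $P_i$, obtaining $O(|P_i|/q)$ lines. For $d\ge D_i$, the polynomials of degree at most $d$ modulo $f_i$ form a space of dimension $\gtrsim D_id^3$. Vanishing on a line imposes at most $d+1$ conditions. So for some $d$ with
\[
D_i\le d\lesssim D_i+\Big(\frac{|P_i|}{qD_i}\Big)^{1/2}\lesssim q^{5/6}+\eta^{1/2}q,
\]
there is a polynomial $h$ of degree at most $d$ which vanishes on the selected lines and is not divisible by $f_i$. If $\eta$ is small, then $h$ vanishes on all of $L_i$, and Proposition \ref{surface} applies. It gives
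\[
|L_i|\lesssim D_id^2+q^{-1/2}|P_i|\lesssim D_i^3+q^{-1}|P_i|+q^{-1/2}|P_i| .
\]
This proves \eqref{component}, and with it Theorem \ref{four}.

\section{Remarks}

In six dimensions the best exponent for the Wolff axiom lies between $13/3$ and $9/2$. The upper bound comes from the product of the Heisenberg and quadric families. The argument of Section \ref{skew-sec} does not seem to close this gap, because the flats $T_x$ may then be four-dimensional.

Theorems \ref{wolff} and \ref{main} show that $(2n+1)/3$ is admissible for all $n\le7$. We expect that it is admissible for all $n$. By Proposition \ref{examples}(a), this would be optimal when $n\equiv1\pmod3$.

The quantity $\sqrt q$ enters the proof of Theorem \ref{four} twice, as the largest possible order of a proper subfield and through Weil's bound. We have shown that the exponent $7/2$ is optimal only when $q$ is a square.

\end{document}
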